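\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\OK}{\mathfrak{O}_K}
\newcommand{\pp}{\mathfrak{p}}

\title[Integers modulo which a matrix has small order]
{On the number of integers modulo which a matrix has small order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a nonsingular diagonalizable integer matrix with two
multiplicatively independent eigenvalues. We prove unconditionally
that, for every sufficiently small $\epsilon>0$, the number of
$N\le x$ modulo which $A$ has order at most $N^{1-\epsilon}$ is
$$
x\exp\left(-(\epsilon+o(1))\frac{\log x\log\log\log x}{\log\log x}\right).
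$$
The upper bound holds for all $\epsilon<1$. It rests on a power saving
for primes: the proportion of $p\le x$ modulo which $A$ has order at
most $p/z$ is $O(z^{-1/8})$, uniformly in $x$ and $z$. We deduce an
upper bound, with the exponent predicted by Pomerance, for the number
of Frobenius pseudoprimes attached to $A$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a nonsingular square matrix with integer entries. For $N$
coprime to $\det A$, write $\ord_N(A)$ for the least $k\ge1$ with
$A^k\equiv I \bmod N$. (Moduli not coprime to $\det A$ are omitted
from all counts and sums below.) One expects $\ord_N(A)$ to exceed
$N^{1-\epsilon}$ for all but very few $N$.

The classical cases are those of an integer $b\neq0,\pm1$ and of a
hyperbolic matrix in $SL_2(\Z)$, the second being motivated by the
quantum ergodicity of cat maps \cite{KR}. Elementary arguments
show that the order is usually a little larger than $N^{1/2}$
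\cite{EM,KR,KP}. Building on the work of Hooley \cite{Hooley},
Kurlberg \cite{Kurlberg} deduced from the Generalized Riemann
Hypothesis (GRH) that in both cases the order exceeds
$N^{1-\epsilon}$ on a set of density one. Proofs of GRH have very
recently been announced; see \cite{Liu} and the references there. We
make no use of them.

Two questions remain even when GRH is granted. What happens for larger
matrices? And how many exceptional $N$ are there?

The difficulty in the first question is that the eigenvalues modulo
$p$ may generate a field with $p^3$ or more elements. The order can
then lack a prime factor of $p^2+p+1$, say, that is far larger than
$p^{1/2}$, and the Chebotarev density Theorem says nothing about such
factors. (See \cite{Jarviniemi} for a discussion in terms of linear
recurrences.)

For the second question, write $\log_k$ for the $k$-fold iterated
logarithm and put
$$
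L(x)=\exp\left(\frac{\log x\,\log_3x}{\log_2x}\right).
$$
Pollack \cite{Pollack} showed that Carmichael's function $\lambda(N)$
is at most $x^{1-\epsilon}$ for no more than $x/L(x)^{\epsilon+o(1)}$
integers $N\le x$, and that this is sharp under a hypothesis on smooth
shifted primes. For $\ord_N(2)$ he obtained the exponent
$\epsilon-1/2$, which is nontrivial only for $\epsilon>1/2$. He
suggested that the true exponent is again $\epsilon$, and noted that
the upper bound would follow from a power saving in the number of
exceptional primes. No such saving is known, even on GRH.

We answer both questions for all matrices other than those which
reduce to the two classical cases. Say that $A$ has {\em higher rank}
if it is nonsingular, is diagonalizable over $\C$, and has two
multiplicatively independent eigenvalues. For instance, every matrix
in $SL_3(\Z)$ with irreducible characteristic polynomial has higher
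rank, so the results apply to the period of the Tribonacci sequence
modulo $N$.

\begin{thm}
\label{t:integers}
Let $A$ have higher rank and fix $\epsilon\in(0,1)$. As $x\to\infty$,
\begin{equation}
\label{e:main}
|\{N\le x:\ \ord_N(A)\le N^{1-\epsilon}\}|
\le \frac{x}{L(x)^{\epsilon+o(1)}}.
\end{equation}
There is an $\epsilon_0=\epsilon_0(A)>0$ such that equality holds in
\eqref{e:main} for all $\epsilon<\epsilon_0$. On GRH one may take
$\epsilon_0=1/2$.
\end{thm}

Only the last sentence is conditional. In particular
$\ord_N(A)>N^{1-\epsilon}$ on a set of density one, with no
hypothesis. The main input is the following estimate for prime moduli.

\begin{thm}
\label{t:primes}
Let $A$ have higher rank. For all $x\ge2$ and $z\ge1$,
$$
|\{p\le x:\ \ord_p(A)\le p/z\}|\ll_A\frac{\pi(x)}{z^{1/8}}.
$$
\end{thm}

Thus $\ord_p(A)>p/f(p)$ for almost all $p$, however slowly $f$ tends to
infinity, and $\ord_p(A)>p^{1-\epsilon}$ for all but
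$O(x^{1-\epsilon/8})$ primes $p\le x$. We have not tried to optimize
the exponent $1/8$.

Small orders also govern the number of pseudoprimes. Pomerance
\cite{Pomerance} bounded the number of pseudoprimes to the base $2$ up
to $x$ by $x/L(x)^{1/2}$, and conjectured that the correct exponent is
$1+o(1)$. In higher rank we obtain an upper bound with this exponent.

\begin{thm}
\label{t:pseudo}
Let $A$ have higher rank and fix an integer $r\ge1$. The number of
composite $N\le x$ such that $A^{N^r-1}\equiv I\bmod N$ is at most
$x/L(x)^{1+o(1)}$.
\end{thm}

Let $f\in\Z[X]$ be monic and squarefree, with $f(0)\ne0$ and with two
multiplicatively independent roots. Every Frobenius pseudoprime with
respect to $f$, in the sense of Grantham \cite{Grantham}, satisfies the
congruence in Theorem~\ref{t:pseudo} for the companion matrix of $f$
and $r=(\deg f)!$.

{\em Remarks:}
If $A$ is not diagonalizable then $\ord_N(A)\gg_A N$, as one sees from
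the entry $k\lambda^{k-1}$ in the $k$-th power of a Jordan block. The
remaining matrices are those called exceptional by Corvaja, Rudnick and
Zannier \cite{CRZ}. They include the integers $b$ and the hyperbolic
elements of $SL_2(\Z)$. {\em For these we do not prove the upper
bounds}, and the corresponding questions stay open. The lower bound in
Theorem~\ref{t:integers} does hold for them, and for $\lambda(N)$, with
the same proof.

When the eigenvalues are rational, a power saving as in
Theorem~\ref{t:primes} can be derived from GRH by combining Hooley's
method with a bound of Matthews \cite{Matthews}; compare \cite{CP}. Our
proof uses no $L$-functions. Its main point is that if $p=qm+1$ and
$\alpha^m\equiv\beta^m\equiv1$, then
$$
(k+m,\ \alpha^{k+m},\ \beta^{k+m})\equiv
(k-1/q,\ \alpha^k,\ \beta^k) \mod p.
$$
The points on the left belong to a single sequence that does not depend
on $q$, so one auxiliary function serves for all $q$ of a given size.

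Auxiliary functions have been combined with congruences modulo many
primes by Perelli and Zannier \cite{PZ}, and Frobenius congruences are
used in this way in recent work on Landau--Siegel zeros (see
\cite{Banks}). Lemma~\ref{l:determinant} is modeled on the
interpolation determinant proof of the six exponentials theorem (see
\cite{Waldschmidt}). The lower bound in Theorem~\ref{t:integers} adapts
a construction of Erd\H{o}s \cite{Erdos}, also used in \cite{Pollack};
we ask only for a smooth {\em divisor} of $p-1$, and so need no
hypothesis. The deduction of Theorem~\ref{t:pseudo} follows
\cite{Pomerance}.

\section{Preliminaries}

\subsection{Notation}

From now on $A$ is a fixed matrix of higher rank, and implied constants
may depend on it. The letters $p$ and $\ell$ denote primes, and
$\omega(m)$ is the number of distinct prime factors of $m$. Let $K$ be
the splitting field of the characteristic polynomial of $A$, with ring
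of integers $\OK$, discriminant $D_K$ and degree $\nu=[K:\Q]$. Let
$\Gamma\subset K^\times$ be the group generated by the eigenvalues
$\lambda_1,\dots,\lambda_n$. It is stable under $\gal(K/\Q)$, and the
vector space $V=\Gamma\otimes\Q$ has dimension at least two.

Call $p$ {\em good} if $p\nmid D_K\det A$ and $A$ is diagonalizable
modulo every prime $\pp\mid p$ of $K$. All but finitely many primes are
good. For good $p$ and $\pp\mid p$, the order of $A$ modulo $p$ is the
order of the image of $\Gamma$ in the cyclic group $(\OK/\pp)^\times$.
Hence
\begin{equation}
\label{e:divides}
\ord_p(A)\mid p^\nu-1,
\end{equation}
and $\ord_p(A)\mid p-1$ if $p$ splits completely in $K$. If $\sigma$ is
the Frobenius element of $\pp$, then $\sigma\gamma\equiv\gamma^p\bmod
\pp$ for all $\gamma\in\Gamma$.

We will also use that the congruence $a^j\equiv1\bmod m$ has at most
$2j^{\omega(m)}$ solutions modulo $m$.

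\subsection{Sizes of algebraic numbers}

For $\xi\in K$ let $\|\xi\|$ be the largest absolute value of a
conjugate of $\xi$. Suppose that $\xi\in\OK$ is nonzero, and that for
every $p$ in a set $S$ there is a prime $\pp\mid p$ with
$\xi\in\pp^a$. Taking norms gives
\begin{equation}
\label{e:norm}
a\sum_{p\in S}\log p\le\nu\log\|\xi\|.
\end{equation}

Put $\Delta=|\det A|$, so that $\Delta\lambda_i^{\pm1}\in\OK$. We say
that $\gamma\in\Gamma$ has {\em length} at most $H$ if it is a product
of at most $H$ factors $\lambda_i^{\pm1}$. In that case
\begin{equation}
\label{e:length}
\Delta^H\gamma\in\OK,\qquad \|\Delta^H\gamma\|\le e^{O(H)}.
\end{equation}

We need Siegel's lemma in the following form. Consider $R\ge1$
homogeneous linear equations in $U\ge2\nu R$ unknowns, whose
coefficients $a\in\OK$ satisfy $\|a\|\le B$, where $B\geq 1$. Then
there is a nonzero solution $(c_j)\in\Z^U$ with
\begin{equation}
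\label{e:siegel}
\log\max_j|c_j|\ll\frac RU\log(2UB).
\end{equation}
Indeed, expanding in an integral basis gives $\nu R$ equations over
$\Z$ with coefficients $O(B)$, to which the usual lemma applies.

The next lemma is well known \cite{Hooley,Matthews}.

\begin{lem}
\label{l:matthews}
Fix $\alpha,\beta\in\Gamma$ and let $y\ge1$.
\begin{enumerate}
\item[(a)] If $\alpha$ is not a root of unity, then $\sum\log p\ll
y^2$, the sum being over the good $p$ such that $\alpha$ has order at
most $y$ modulo some $\pp\mid p$.
\item[(b)] If $\alpha,\beta$ are multiplicatively independent, then
$\sum\log p\ll y^{3/2}$, the sum being over the good $p$ such that
$\alpha,\beta$ generate a group of order at most $y$ modulo some
$\pp\mid p$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), $\pp$ divides $\alpha^i-1$ for some $1\le i\le y$. In (b), the
box principle shows that $\pp$ divides $\alpha^i\beta^j-1$ for some
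$(i,j)\ne(0,0)$ with $|i|,|j|\le y^{1/2}$. In each case multiply all
these nonzero numbers together, clear denominators by
\eqref{e:length}, and apply \eqref{e:norm}.
\end{proof}

\subsection{The Chebotarev density Theorem}

The following is needed only for the lower bound in
Theorem~\ref{t:integers}. Let $\zeta_d=e^{2\pi i/d}$.

\begin{lem}
\label{l:chebotarev}
There is a $\theta=\theta(K)\in(0,1/2)$ with the following property.
For every large $D$ there is a prime $\ell_0$ such that, if $d\le D$ is
squarefree and coprime to $2\ell_0D_K$, and $X=D^{1/\theta}$, then
$\gg X/(d\log X)$ primes $p\le X$ split completely in $K(\zeta_d)$.
On GRH every $\theta\in(0,1/2)$ has this property.
\end{lem}

\begin{proof}
On GRH the number of such primes is
$$
\frac{\Li(X)}{[K(\zeta_d):\Q]}+O(X^{1/2}\log(dX))
$$
by \cite[Th\'eor\`eme 4]{Serre}, which proves the last assertion.

For the first, apply the theorem of Thorner and Zaman
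\cite[Theorem 1.4]{TZ} with the abelian subgroup
$\gal(K(\zeta_d)/K)$, whose characters have conductors of norm at most
$d^\nu$. It gives constants $c_1,c_2>0$, depending on $K$, such that
for $X\ge(2d)^{c_1}$ the number of these primes is
$$
\frac{\Li(X)-\Li(X^{\beta_1})}{[K(\zeta_d):\Q]}
\left(1+O\left(e^{-c_2\log X/\log2d}+e^{-c_2\sqrt{\log X}}\right)\right).
$$
Here $\beta_1$ is the possible exceptional real zero of the
$L$-function of a real character of $\gal(K(\zeta_d)/K)$, and the term
containing it is omitted if there is none. For small $\theta$ and large
$D$ the last factor is at least $1/2$. It is therefore enough to
arrange that $\beta_1\le1-c_3/\log D$ for some $c_3=c_3(K)>0$.

For the trivial character this holds once $D$ is large. The other real
characters correspond to the fields $K(\sqrt{\pm d'})$, where $1<d'\mid
d$ and $\pm d'\equiv1\bmod 4$. By \cite[Lemma 3]{Stark}, the zeta
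function of a field $F\ne\Q$ has at most one real zero, counted with
multiplicity, exceeding $1-1/(4\log|D_F|)$. Take for $F$ the compositum
of two of the fields above, so that $\log|D_F|\ll\log D$. We find that,
for suitable $c_3$, at most one squarefree $d'\le D$ coprime to $2D_K$
gives a zero exceeding $1-c_3/\log D$. Let $\ell_0$ be a prime factor
of this $d'$ if it exists, and let $\ell_0=2$ otherwise.
\end{proof}

\section{Proof of Theorem \ref{t:primes}}

We will sort the primes by the action of Frobenius on $V$. The first
result handles the case in which it acts as $\pm1$.

\begin{prop}
\label{p:auxiliary}
Fix multiplicatively independent $\alpha,\beta\in\Gamma$ and a sign
$s=\pm1$. For $x\ge2$ and an integer $q\ge1$, let $S_q$ be the set of
good primes $p\in(x/2,x]$ such that $q\mid p-s$ and
$$
\alpha^{(p-s)/q}\equiv\beta^{(p-s)/q}\equiv1\mod\pp
$$
for some $\pp\mid p$. Then for every $Q\ge1$ the sum of $\log p$ over
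$\bigcup_{Q\le q<2Q}S_q$ is $O(xQ^{-1/8})$.
\end{prop}

\begin{proof}
Put $M=2x/Q$, so that $(p-s)/q\le M$ throughout. If $Q>x^{2/5}$,
Lemma~\ref{l:matthews}(b) gives the bound $O(M^{3/2})=O(xQ^{-1/4})$. If
$Q$ is bounded, Chebyshev's estimate suffices. So we may suppose that
$Q$ is large and $Q\le x^{2/5}$, whence $M\ge Q^{3/2}$.

Let $\delta=Q^{-1/7}$, and call $q\in[Q,2Q)$ {\em heavy} if $\sum_{p\in
S_q}\log p\ge\delta M$. We claim that
\begin{equation}
\label{e:heavy}
|\{q:\ q\text{ is heavy}\}|\ll\delta^{-6}\log^2Q.
\end{equation}
The Brun--Titchmarsh inequality gives $\sum_{p\in S_q}\log p\ll
x/\phi(q)\ll M\log Q$ for every $q\in[Q,2Q)$. Thus \eqref{e:heavy}
bounds the sum in the Proposition by
$$
O(Q\delta M+\delta^{-6}M\log^3Q)=O(xQ^{-1/7}\log^3Q),
$$
which is enough.

To prove \eqref{e:heavy}, let $\kappa\in(0,1)$ be a small constant and
put
$$
J=\left\lfloor\frac{\kappa\delta M}{\log Q}\right\rfloor,\qquad
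D=\left\lceil\frac{\log Q}{\kappa^2\delta^2}\right\rceil,\qquad
T=\left\lfloor\frac{\kappa\delta M}{D}\right\rfloor .
$$
Until $\kappa$ is chosen, implied constants are independent of it, and
$Q$ is large in terms of $\kappa$. Since $\delta M\ge Q^{19/14}$ and
$\delta^{-6}=Q^{6/7}$, we have
\begin{equation}
\label{e:parameters}
JD\ge\frac{M}{2\kappa\delta},\qquad
T\ge\frac{\kappa\delta M}{2D}\ge2D^2,\qquad
\log(JD^2)\le\kappa\delta M .
\end{equation}

{\em The auxiliary function:} For an indeterminate $X$ and an integer
$k\ge0$ let
$$
F(X,k)=\sum_{0\le j<J}\ \sum_{0\le u,v<D}
c_{juv}\binom Xj(\alpha^u\beta^v)^k .
$$
We choose integers $c_{juv}$, not all zero, such that
\begin{equation}
\label{e:vanish}
F(k,k)=0\qquad\text{for all integers }0\le k\le2M.
\end{equation}
These are at most $3M$ equations in $JD^2$ unknowns, and $JD^2\geq
6\nu M$. We have $\binom kj\le2^{2M}$, and $(\alpha^u\beta^v)^k$ has
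length $O(DM)$. So \eqref{e:length}, \eqref{e:siegel} and
\eqref{e:parameters} provide a solution with
\begin{equation}
\label{e:coefficients}
\log\max|c_{juv}|\ll\frac{M}{JD^2}\cdot DM\ll\kappa\delta M .
\end{equation}

{\em New zeros:} Let $q$ be heavy and $0\le k<T$. We show that
\begin{equation}
\label{e:newzeros}
F(k-s/q,k)=0 .
\end{equation}
The number $\binom{k-s/q}{j}$ is $\ell$-integral for $\ell\nmid q$, and
no prime divides $j!$ more than $j$ times. Hence it becomes an integer
on multiplication by $q^{2J}$. Its absolute value is at most
$\binom{T+j}{j}\le2^{T+J}$. Therefore, for a suitable integer $H\ll
DT$,
$$
\xi=q^{2J}\Delta^HF(k-s/q,k)
$$
lies in $\OK$, and by \eqref{e:parameters} and \eqref{e:coefficients}
$$
\|\xi\|\le\exp\bigl(O(\kappa\delta M+J\log Q+DT)\bigr)
=\exp(O(\kappa\delta M)).
$$

Now take $p\in S_q$ with its prime $\pp$, and put $m=(p-s)/q$. Then
$m\equiv-s/q\bmod p$. As $J\le M\le x/2<p$, the polynomials $\binom Xj$
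have $p$-integral coefficients. Since $\alpha^m\equiv\beta^m\equiv1$
and $k+m\le2M$, \eqref{e:vanish} yields
$$
F(k-s/q,k)\equiv F(k+m,k+m)=0\mod\pp .
$$
Thus $\xi\in\pp$. If $\xi$ were nonzero, \eqref{e:norm} would give
$\delta M\ll\kappa\delta M$. We fix $\kappa$ so small that this is
false, and \eqref{e:newzeros} follows.

{\em Counting the zeros:} The numbers $\alpha^u\beta^v$ are distinct,
so we can write
$$
F(X,k)=\sum_{i=1}^rP_i(X)\gamma_i^k ,
$$
where $1\le r\le D^2$, the $\gamma_i$ are distinct, and the $P_i$ are
nonzero polynomials of degree less than $J$. Consider
$$
W(X)=\det\bigl(P_i(X+h)\gamma_i^h\bigr)_{0\le h<r,\ 1\le i\le r}.
$$
The coefficient of $X^{\sum\deg P_i}$ in $W$ is the product of the
leading coefficients of the $P_i$ and the Vandermonde determinant of
the $\gamma_i$. So $W$ is nonzero, and its degree is less than $D^2J$.

If $q$ is heavy and $0\le k\le T-r$, then by \eqref{e:newzeros} the
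vector $(\gamma_i^k)_i$ lies in the kernel of the matrix at $X=k-s/q$.
Each heavy $q$ therefore gives at least $T/2$ zeros of $W$, and
different $q$ give different zeros. The number of heavy $q$ is thus at
most $2D^2J/T\le4D^3/\log Q$. This proves \eqref{e:heavy}.
\end{proof}

When Frobenius has larger order on $V$, we use it to produce a second
coordinate.

\begin{lem}
\label{l:determinant}
Suppose that $\sigma\in\gal(K/\Q)$ and that $\sigma^2$ is not the
identity on $V$. Let $y\ge1$, and let $S$ be the set of good $p$ such
that $\ord_p(A)\le y$ and some $\pp\mid p$ has Frobenius element
$\sigma$. Then $\sum_{p\in S}\log p\ll y$.
\end{lem}

\begin{proof}
There are $d\ge3$ and $\alpha\in\Gamma$ such that the image of $\alpha$
in $V$ is nonzero and is killed by $\Phi_d(\sigma)$, where $\Phi_d$ is
the $d$-th cyclotomic polynomial. The $\Q[\sigma]$-module generated by
this image is isomorphic to $\Q(\zeta_d)$, with $\sigma$ acting as
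$\zeta_d$. For $b=(i,j)\in\Z^2$ put
$$
\gamma_b=\alpha^i(\sigma\alpha)^j,\qquad
P_b=(\gamma_b,\sigma\gamma_b)\in(K^\times)^2 .
$$
Since $\zeta_d$ is irrational, $(u+v\zeta_d)(i+j\zeta_d)\ne0$ for
nonzero $(u,v),(i,j)\in\Z^2$. Hence
\begin{equation}
\label{e:nondegenerate}
\gamma_b^u(\sigma\gamma_b)^v\ne1\qquad
\text{if }b\ne0\text{ and }(u,v)\ne0 .
\end{equation}
In particular the points $P_b$ are distinct.

Let $D=\lceil(2y)^{1/2}\rceil$. We claim that no nonzero
$F\in\C[Z_1,Z_2]$ of degree less than $D$ in each variable vanishes at
all $P_b$ with $b\in\{0,\dots,4D\}^2$. Suppose that $F$ does. We may
assume that neither $Z_1$ nor $Z_2$ divides $F$. Let
$B=\{0,\dots,2D\}^2$, and for $b\in B$ put $F_b(Z)=F(P_bZ)$, with
coordinatewise multiplication. Every $F_b$ vanishes at the $(2D+1)^2$
points $P_{b'}$, $b'\in B$.

If the $F_b$ had no common factor, some linear combination of them
would be coprime to $F$. Both polynomials have total degree less than
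$2D$, so this contradicts B\'ezout's Theorem. Hence the $F_b$ have a
common irreducible factor $G$, and $G$ is not a monomial. Then
$G(P_b^{-1}Z)$ divides $F$ for every $b\in B$. As $F$ has fewer than
$2D$ irreducible factors, two of these polynomials are proportional.
Comparing the coefficients of two monomials of $G$ contradicts
\eqref{e:nondegenerate}, and the claim follows.

We can therefore select $D^2$ indices $b\in\{0,\dots,4D\}^2$ such that
$$
\xi=\det\bigl(\Delta^H\gamma_b^u(\sigma\gamma_b)^v\bigr)_{b,\ 0\le u,v<D}
$$
is nonzero. Here $H\ll D^2$ is chosen by \eqref{e:length} so that the
entries lie in $\OK$, and then $\log\|\xi\|\ll D^4$.

Let $p\in S$ and let $\pp\mid p$ have Frobenius element $\sigma$. Then
$\sigma\gamma_b\equiv\gamma_b^p$, so modulo $\pp$ the row indexed by
$b$ depends only on $\gamma_b\bmod\pp$. This takes at most
$\ord_p(A)\le D^2/2$ values. Subtracting congruent rows from one
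another, we find that $\xi\in\pp^a$ with $a=\lceil D^2/2\rceil$. By
\eqref{e:norm}, $\sum_{p\in S}\log p\ll D^2\ll y$.
\end{proof}

We now prove Theorem~\ref{t:primes}. A prime that is not good can be
counted only if $z\ll1$, and may be ignored. Fix
$\sigma\in\gal(K/\Q)$, and let $S$ be the set of good $p\in(x/2,x]$
such that $\ord_p(A)\le p/z$ and some $\pp\mid p$ has Frobenius element
$\sigma$. It is enough to show that
\begin{equation}
\label{e:dyadic}
\sum_{p\in S}\log p\ll xz^{-1/8},
\end{equation}
since the Theorem then follows by summing over $\sigma$ and over dyadic
intervals. We may assume $z\le x$, as $S$ is empty otherwise.

Note that if $\sigma$ acts as $s=\pm1$ on the image of
$\gamma\in\Gamma$ in $V$, then $\sigma\gamma/\gamma^s$ is a root of
unity. After replacing $\gamma$ by a power we thus have
$\sigma\gamma=\gamma^s$, and so $\gamma^{p-s}\equiv1\bmod\pp$.

{\em First case: $\sigma^2\ne1$ on $V$.} Lemma~\ref{l:determinant} with
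$y=x/z$ bounds the sum in \eqref{e:dyadic} by $O(x/z)$.

{\em Second case: $\sigma$ has both $1$ and $-1$ as eigenvalues on
$V$.} Choose $\alpha,\beta\in\Gamma$ of infinite order with
$\sigma\alpha=\alpha$ and $\sigma\beta=\beta^{-1}$. Their orders modulo
$\pp$ divide $p-1$ and $p+1$ respectively, so the greatest common
divisor of these orders is at most $2$. Both divide $\ord_p(A)$. For
$p\in S$ one of them is therefore at most $(2x/z)^{1/2}$, and
Lemma~\ref{l:matthews}(a) again gives the bound $O(x/z)$.

{\em Third case: $\sigma$ acts on $V$ as a scalar $s=\pm1$.} Since
$\dim V\ge2$, there are multiplicatively independent
$\alpha,\beta\in\Gamma$ with $\sigma\alpha=\alpha^s$ and
$\sigma\beta=\beta^s$. For $p\in S$ let $m$ be the order of the group
they generate modulo $\pp$. Then $m$ divides both $p-s$ and
$\ord_p(A)$. So $p\in S_q$ with $q=(p-s)/m\ge z/2$. Summing
Proposition~\ref{p:auxiliary} over the powers of two $Q>z/4$ gives
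\eqref{e:dyadic}.

As $\sigma$ has finite order, one of the three cases occurs. This
completes the proof of Theorem~\ref{t:primes}.

\section{Proof of Theorems \ref{t:integers} and \ref{t:pseudo}}

For squarefree $N$ the order of $A$ is the least common multiple of the
orders modulo the primes dividing $N$, and we must control the common
factors of these. We do so by adding one prime at a time. If $p\nmid N$
and $m=\ord_N(A)$, then
\begin{equation}
\label{e:step}
\ord_{Np}(A)=m\cdot\ord_p(A^m).
\end{equation}
What we need is thus an estimate for $\ord_p(A^m)$ that is uniform in
$m$.

Throughout this section $\eta\in(0,1/2)$ is fixed, implied constants
may depend on it, $x$ is large, and $L=L(x)$. Put
$$
t=(1-\eta)^3\,\frac{\log_3x}{\log_2x},\qquad
\text{so that}\qquad x^t=L^{(1-\eta)^3}.
$$

\begin{lem}
\label{l:onestep}
Uniformly for positive integers $m\le x^\nu$,
$$
\sum_{\substack{p\le x\\ p\text{ good}}}
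\frac1p\left(\frac{p}{\ord_p(A^m)}\right)^t\ll(\log x)^{1-1/(2\nu)}.
$$
\end{lem}

\begin{proof}
Put
$$
i_p=\max(1,p/\ord_p(A)),\quad g_p=\gcd(p^\nu-1,m),\quad
h_p=\min(g_p,p).
$$
By \eqref{e:divides} we have $\ord_p(A^m)\ge\ord_p(A)/g_p$, and
trivially $\ord_p(A^m)\ge1$. So $p/\ord_p(A^m)\le i_ph_p$. Let
$t_1=t/(1-\eta)$ and $t_2=t/(1-\eta)^2$. Young's inequality gives
$$
(i_ph_p)^t\le i_p^{t/\eta}+h_p^{t_1}.
$$
Theorem~\ref{t:primes} implies that $\sum_{p\le X}i_p^{1/9}\ll\pi(X)$
for all $X\ge2$. Since $t/\eta\le1/9$, partial summation gives
$\sum_{p\le x}i_p^{t/\eta}/p\ll\log_2x$. It remains to bound $\sum
h_p^{t_1}/p$.

Suppose first that every prime factor of $g_p$ is at most $p^\eta$. The
largest divisor $d$ of $g_p$ not exceeding $p$ then satisfies
$h_p^{1-\eta}\le d<p$, so $h_p^{t_1}\le d^{t_2}$. By the
Brun--Titchmarsh inequality, the sum of $1/p$ over the primes
$p\in(d,x]$ in one reduced class modulo $d$ is $O(\log_2x/\phi(d))$.
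Since $p^\nu\equiv1\bmod d$, the primes under consideration contribute
$$
\ll\log_2x\sum_{d\mid m}\frac{\nu^{\omega(d)}d^{t_2}}{\phi(d)}
\le\log_2x\cdot\exp\Bigl(O\Bigl(\sum_{\ell\mid m}\ell^{t_2-1}\Bigr)\Bigr).
$$
Now $(\log x)^{t_2}=(\log_2x)^{1-\eta}$ and $\omega(m)\ll\log x$.
Separating the primes $\ell\le\log x$ from the others, we get
$$
\sum_{\ell\mid m}\ell^{t_2-1}\ll(\log_2x)^{1-\eta}\log_3x=o(\log_2x).
$$
The contribution is therefore at most $(\log x)^{o(1)}$.

For each remaining $p$ there is a prime $\ell\mid m$ with $\ell>p^\eta$
and $p^\nu\equiv1\bmod\ell$. Given $\ell$, such $p$ lie in at most
$\nu$ classes modulo $\ell$ and satisfy $\ell^{1/\nu}<p<\ell^{1/\eta}$.
As $t_1\to0$, they contribute
$$
\ll\ell^{t_1/\eta}\left(\ell^{-1/\nu}+\frac{\log\ell}{\ell}\right)
\ll\ell^{-1/(2\nu)}.
$$
The sum of this over the $O(\log x)$ primes $\ell\mid m$ is $O((\log
x)^{1-1/(2\nu)})$.
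\end{proof}

\begin{lem}
\label{l:moment}
We have
$$
\sum_{N\le x}\frac1N\left(\frac{N}{\ord_N(A)}\right)^t\le L^{o(1)}.
$$
\end{lem}

\begin{proof}
Let $B\ll(\log x)^{1-1/(2\nu)}$ be the bound of Lemma~\ref{l:onestep}.
Consider first products $N=p_1\cdots p_k\le x$ of $k$ distinct good
primes. Put $m_0=1$ and $m_j=\ord_{p_1\cdots p_j}(A)$. Then $m_j\le
x^\nu$ by \eqref{e:divides}, and by \eqref{e:step}
$$
\frac1N\left(\frac{N}{\ord_N(A)}\right)^t
=\prod_{j=1}^k\frac1{p_j}
\left(\frac{p_j}{\ord_{p_j}(A^{m_{j-1}})}\right)^t .
$$
Sum over $p_k$, then over $p_{k-1}$, and so on. Each sum is at most
$B$, and each $N$ arises from $k!$ orderings. So the squarefree
products of good primes contribute at most $\sum_kB^k/k!=e^B=L^{o(1)}$.

In general write $N=N_1N_2$, where $N_1$ is the product of the good
primes dividing $N$ exactly once. We have
$\ord_N(A)\ge\ord_{N_1}(A)$. The number $N_2$ is squarefull apart from
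a bounded factor, so $\sum N_2^{t-1}\ll1$ once $t\le1/4$. The Lemma
follows.
\end{proof}

\subsection{The upper bound in Theorem \ref{t:integers}}

If $x/L<N\le x$ and $\ord_N(A)\le N^{1-\epsilon}$, then the term of $N$
in Lemma~\ref{l:moment} is at least $x^{-1}(x/L)^{\epsilon t}$. The
left side of \eqref{e:main} is thus at most
$$
\frac xL+x\,(x/L)^{-\epsilon t}L^{o(1)}
=\frac{x}{L^{(1-\eta)^3\epsilon+o(1)}}.
$$
Since $\eta$ is arbitrary, \eqref{e:main} follows.

\subsection{The lower bound in Theorem \ref{t:integers}}

We show that any $\theta$ as in Lemma~\ref{l:chebotarev} can serve as
$\epsilon_0$. Let $\epsilon<\theta$, and take $\eta$ so small that
$\epsilon'=(\epsilon+\eta)/(1-\eta)<\theta$. Put
$$
y=\frac{\log x}{\log_2x},\quad u=\lfloor\log_2x\rfloor,\quad
D=y^u,\quad X=D^{1/\theta},\quad
k=\left\lceil\frac{\epsilon'\log x}{\log D}\right\rceil .
$$
Let $\mathcal D$ be the set of products of $u$ distinct primes from
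$(y^{1-\eta},y]$, none equal to the prime $\ell_0$ of
Lemma~\ref{l:chebotarev}. The reciprocals of the primes in this
interval have sum $-\log(1-\eta)+o(1)$, which still exceeds $\eta$
after any $u$ of them are removed. Hence
$$
\sum_{d\in\mathcal D}\frac1d\ge\frac{\eta^u}{u!}.
$$

Let $\mathcal P$ be the set of primes $p\le X$ that split completely in
$K$ and satisfy $p\equiv1\bmod d$ for some $d\in\mathcal D$. An integer
below $X$ has $O(u)$ prime factors exceeding $y^{1-\eta}$, and hence at
most $e^{O(u)}$ divisors in $\mathcal D$. Since $\log X\ll u^2$,
Lemma~\ref{l:chebotarev} gives
$$
|\mathcal P|\ge X\exp(-u\log u-O(u)).
$$
In particular $|\mathcal P|\ge k$.

Consider the integers $N=p_0p_1\cdots p_k\le x$, where $p_1,\dots,p_k$
are distinct elements of $\mathcal P$ and $p_0\in(X,x/X^k]$ is a prime
that splits completely in $K$. As $X^k=x^{\epsilon'/\theta+o(1)}$ and
$X=x^{o(1)}$, there are $\gg x/(X^k\log x)$ choices for $p_0$. We have
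$$
ku=(\epsilon'+o(1))\frac{\log x}{\log_2x},\qquad
k\log k\ll\frac{\log x}{\log_2x}.
$$
So the number of these $N$ is
$$
\gg\left(\frac{|\mathcal P|}{k}\right)^k\frac{x}{X^k\log x}
\ge\frac{x}{L^{\epsilon'+o(1)}}.
$$

For such an $N$ choose $d_i\in\mathcal D$ dividing $p_i-1$ for $1\le
i\le k$, and let $W=\prod_{\ell\le y}\ell=x^{o(1)}$. Every $d_i$
divides $W$, so all of $p_0-1,\dots,p_k-1$ divide
$$
W(p_0-1)\prod_{i=1}^k\frac{p_i-1}{d_i}.
$$
The primes $p_i$ are good and split completely, so $\ord_N(A)$ divides
this number too. Since $d_1\cdots d_k\ge D^{(1-\eta)k}\ge
x^{\epsilon+\eta}$, we conclude that
$$
\ord_N(A)\le Nx^{-\epsilon-\eta+o(1)}\le N^{1-\epsilon}.
$$
Letting $\eta\to0$ completes the proof of Theorem~\ref{t:integers}.

\subsection{Pseudoprimes}

Let $N\le x$ be composite with $\ord_N(A)\mid N^r-1$. We may discard
the $N\le x/L$. We will use that, for fixed $j$ and $m\le x^{O(1)}$,
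the congruence $a^j\equiv1\bmod m$ has at most
$2j^{\omega(m)}=L^{o(1)}$ solutions.

Suppose first that $N=pN'$ with $p>L^3$. Then $p$ is good, $N'>1$, and
by \eqref{e:divides}
$$
(N')^{r\nu}\equiv1\mod\ord_p(A).
$$
If $N'\le L^2$, then $\ord_p(A)\le L^{2r\nu}$, and
Lemma~\ref{l:matthews}(a) leaves only $L^{O(1)}$ possibilities for $N$.
Otherwise $p<x/L^2$, and the number of such $N$ is at most
$$
L^{o(1)}\sum_{L^3<p<x/L^2}\left(1+\frac{x}{p\,\ord_p(A)}\right).
$$
The primes with $\ord_p(A)>L$ contribute $O(x\log x/L)$ to the sum. By
Lemma~\ref{l:matthews}(a) there are $O(L^2)$ other primes, and each
contributes $O(x/L^3)$. This case therefore gives at most
$x/L^{1+o(1)}$ integers.

If all prime factors of $N$ are at most $L^3$, then $N=dN'$ with
$x/L^4<d\le x/L$, and $(dN')^r\equiv1\bmod\ord_d(A)$. Since
$\ord_d(A)\le d^{n^2}$, the number of such $N$ is at most
$$
L^{o(1)}\sum_{x/L^4<d\le x/L}\left(1+\frac{x}{d\,\ord_d(A)}\right).
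$$
The terms $1$, together with all terms having $\ord_d(A)>L$, contribute
$O(x\log x/L)$. The remaining $d$ satisfy $d/\ord_d(A)\ge x/L^5$, so by
Lemma~\ref{l:moment} the sum of their reciprocals is at most
$$
(x/L^5)^{-t}L^{o(1)}=L^{-(1-\eta)^3+o(1)}.
$$
As $\eta$ is arbitrary, Theorem~\ref{t:pseudo} follows.

\end{document}
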